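\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\numberwithin{equation}{section}
\def\G{\mathcal G}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\bg{\mathbf g}
\def\eps{\varepsilon}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Robust transitivity and SRB measures]{Robust transitivity and SRB measures without partial hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
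We prove a dichotomy on a $C^1$ open and dense set of diffeomorphisms of any closed connected manifold. Either there is a trapping region, or the diffeomorphism is robustly topologically mixing and every nearby $C^2$ diffeomorphism has a hyperbolic SRB measure with full support and basin of full Lebesgue measure. We also obtain finiteness and basin covering of physical measures for all $C^2$ maps in a $C^1$ open and dense set of volume hyperbolic diffeomorphisms. No uniformly expanding or contracting bundle is assumed. The proofs rest on a large deviation bound which is stable under $C^1$ perturbations.
\end{abstract}

\maketitle

\section{Introduction}

A dissipative system can be described topologically, by its transitive pieces, and statistically, by the measures that govern Lebesgue typical orbits. For uniformly hyperbolic systems both descriptions are complete and both survive perturbation. One would like to know how much of this remains true beyond hyperbolicity.

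Let $f$ be a diffeomorphism of a closed connected Riemannian manifold $M$. An invariant probability measure $\mu$ is \emph{physical} if its basin
$$
\mathcal B(\mu,f)=\Big\{x:\ \frac1n\sum_{i=0}^{n-1}\delta_{f^i(x)}\to\mu\Big\}
$$
has positive Lebesgue measure. It is an \emph{SRB measure} if it has a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds. Palis \cite{Pal} conjectured that a dense set of systems has finitely many physical measures, whose basins cover Lebesgue almost every point. Our starting point is the work of Mi--Cao \cite{MC}, which treats partially hyperbolic diffeomorphisms with one-dimensional centers and hyperbolic Gibbs $u$-states.

Partial hyperbolicity is not the natural limit of this problem. Robustly transitive diffeomorphisms may have no uniform bundle \cite{BoV}. What they always have, by Bonatti--D\'iaz--Pujals \cite{BDP}, is a dominated bundle along which volume is expanded. These authors asked whether this suffices for the generic existence of finitely many SRB measures with basin covering. There is a topological counterpart. A $C^1$ generic diffeomorphism without trapping regions is transitive \cite{BC}, and one asks whether it can be approximated by robustly transitive ones. We answer both questions affirmatively:
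\begin{itemize}
\item robustly transitive diffeomorphisms are $C^1$ dense among those that robustly have no trapping region;
\item under volume expansion, finiteness and basin covering hold for \emph{every} $C^2$ map in a $C^1$ open and dense set.
\end{itemize}

\subsection{Statement of main results}
A \emph{trapping region} is an open set $U$ with $f(\overline U)\subset U$. It is \emph{proper} if $U\ne\emptyset,M$.

\begin{theoremalph}\label{A}
There is an open and dense subset of $\Diff^1(M)$ whose elements either have a proper trapping region, or have a $C^1$ neighborhood $\V$ such that
\begin{itemize}
\item every $g\in\V$ is topologically mixing;
\item every $C^2$ diffeomorphism $g\in\V$ has an ergodic hyperbolic SRB measure, whose support is $M$ and whose basin has full Lebesgue measure.
\end{itemize}
\end{theoremalph}

A compact invariant set $K$ is \emph{volume expanding} if it has a dominated splitting $T_KM=E\oplus_\succ F$, possibly with $F=0$, such that $|\det Df^n|_E|>1$ on $K$ for some $n\ge1$. Let $\mathcal E(M)$ be the set of diffeomorphisms whose chain recurrent set is a finite disjoint union of hyperbolic sinks and volume expanding sets. It is $C^1$ open. It contains all partially hyperbolic diffeomorphisms with a strong unstable bundle, all volume hyperbolic ones, and all generic ones with finitely many chain classes.

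\begin{theoremalph}\label{B}
There is a $C^1$ open and dense subset of $\mathcal E(M)$ in which every $C^2$ diffeomorphism has finitely many physical measures, and their basins cover Lebesgue almost every point. Each of them is supported on a sink or is an ergodic hyperbolic SRB measure. Their number is locally constant in the $C^1$ topology.
\end{theoremalph}

Both results follow from the next one. Its point is that it applies to every map in a $C^1$ neighborhood. We call an ergodic measure \emph{good} if its support has a dominated splitting $E^+\oplus_\succ E^-$ with positive exponents along $E^+$ and negative exponents along $E^-$. We write $\mathscr M(x,g)$ for the set of limits of the empirical measures of $x$.

\begin{theoremalph}\label{C}
Let $f$ be $C^1$ generic and let $K$ be volume expanding. There are good measures $\mu_1,\dots,\mu_s$, $s\ge0$, whose supports are distinct quasi-attractors in $K$, with the following property. For every $\eps>0$ there are neighborhoods $W$ of $K$ and $\V$ of $f$ such that, for every $g\in\V$ and Lebesgue almost every $x$ with $\omega(x,g)\subset W$, there is $i$ for which $\mathscr M(x,g)$ lies within $\eps$ of $\mu_i$ and $\omega(x,g)$ lies within $\eps$ of $\supp\mu_i$.
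\end{theoremalph}

The closest earlier results known to us are the following.
\begin{itemize}
\item Finiteness and basin covering hold under sign conditions on center exponents \cite{ABV,BoV,MC,Bur,CM}. Without such conditions a partially hyperbolic diffeomorphism may have no physical measure, even with non-zero exponents almost everywhere \cite{Non}.
\item Qiu \cite{Qiu} obtained physical measures for $C^1$ generic hyperbolic attractors.
\item Abdenur--Crovisier \cite{AC} proved that generic transitive diffeomorphisms are mixing. For isolated chain classes other than $M$, transitivity need not be robust \cite{BCGP}.
\item Among volume preserving maps, stable ergodicity is $C^1$ dense under partial hyperbolicity \cite{ACW}. J. Rodriguez Hertz \cite{RH} has announced the same under domination. Her argument also perturbs the exponents of all Gibbs states at once, along a uniformly expanding lamination.
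\end{itemize}
Our results do not cover chain classes without volume expansion, other than sinks, and density is obtained only in the $C^1$ topology.

The main difficulty is the lack of a strong unstable foliation, and hence of Gibbs $u$-states. We replace them by measures defined through a covering number of orbit segments, which is upper semicontinuous in the $C^1$ topology. A random selection, modelled on the set-pair inequality of Bollob\'as \cite{Bol}, bounds this number by integrals over discs. Random perturbations, in the spirit of Tsujii \cite{Tsu}, bound these integrals by integrals over $M$. This allows us to apply the perturbations of Bochi--Viana \cite{BV}, Shub--Wilkinson and Baraviera--Bonatti \cite{SW,BB}, and Avila--Bochi \cite{AB} to all the new Gibbs states simultaneously.

\subsection{Organization of the paper}
Section \ref{pre} contains preliminaries. Section \ref{gibbs} defines Gibbs states and states two results about them, Theorems \ref{reg} and \ref{pert}. Assuming these, we prove Theorem \ref{C} in Section \ref{pC}, and Theorems \ref{A} and \ref{B} in Section \ref{pAB}. Section \ref{discs} bounds covering numbers by integrals over discs. Theorems \ref{reg} and \ref{pert} are proved in Sections \ref{preg} and \ref{ppert}.

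\section{Preliminary}\label{pre}

\subsection{Notations}
Let $d=\dim M$ and normalize $\Leb(M)=1$. Measures are compared in the Prokhorov metric, and $\mu(\phi)=\int\phi\,{\rm d}\mu$. We write $\Inv(g,W)$ for the maximal invariant set in $W$, and $W\Subset W'$ for $W\subset{\rm int}\,W'$. A \emph{quasi-attractor} is a chain class with a basis of trapping neighborhoods. A dominated splitting $E_1\oplus_\succ\dots\oplus_\succ E_l$ has \emph{type} $\{p_1,\dots,p_{l-1}\}$, where $p_j=\dim(E_1\oplus\dots\oplus E_j)$. The \emph{index} of a hyperbolic periodic orbit is its unstable dimension.

\subsection{Generic properties}
A $C^1$ generic diffeomorphism satisfies the following.
\begin{itemize}
\item[(G1)] Periodic orbits are hyperbolic. Every ergodic measure is a limit of periodic orbits that converge to its support in the Hausdorff topology \cite{ABC}.
\item[(G2)] The chain class of a periodic orbit $O$ is its homoclinic class $H(O)$. It is a quasi-attractor if it contains $W^u(O)$. Isolated chain classes are homoclinic classes \cite{BC}.
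\item[(G3)] If $O,O'$ lie in one class and the index of $O$ is at least that of $O'$, then $W^u(O)$ meets $W^s(O')$ transversely. All intermediate indices occur in the class \cite{ABCDW}.
\item[(G4)] An isolated class which is not a sink is volume expanding \cite{BDP,Cro}.
\item[(G5)] If $H(O)=M$, then $W^u(o)$ meets $W^s(o')$ transversely for all $o,o'\in O$ \cite{AC}.
\item[(G6)] If $H(O)$ contains a periodic orbit of larger index, then $O$ is homoclinically related to a $cs$-blender-horseshoe \cite{BD}.
\end{itemize}

\subsection{Horizontal and vertical pairs}
Let $K_0$ be a volume expanding set of $f_0$ and put $k=\dim E$. If $F=0$, the points whose orbit stays near $K_0$ have zero measure for every nearby map, and there is nothing to prove. So assume $k<d$. Take an adapted metric and extend $E,F$ continuously. We fix a small compact neighborhood $W_0$ of $K_0$, a small $C^1$ neighborhood $\U$ of $f_0$, and a small $r>0$. By the Lindel\"of property, countably many such choices cover all pairs $(f,K)$. It therefore suffices to work with one of them. All compact sets $W,W',K$ below lie in ${\rm int}\,W_0$. The letter $C$ denotes constants independent of the small parameters being chosen, and $L\ge2$ bounds the Lipschitz constants of $g^{\pm1}$ for $g\in\U$.

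For a sequence $\bg=(g_t)$ in $\U$, an \emph{orbit} is a sequence $x=(x_0,\dots,x_n)$ in $W_0$ with $x_{t+1}=g_t(x_t)$. Put $S_n\phi(x)=\sum_{t<n}\phi(x_t)$. The function $1_W$ on orbits indicates that all the points lie in $W$.

A vector is \emph{horizontal} if $\|v^F\|\le\|v^E\|$, and \emph{vertical} if $\|v^F\|\ge\|v^E\|$. Two points at distance at most $r$ are horizontal, or vertical, if the geodesic joining them is so at its midpoint. A pairwise horizontal set lies in a Lipschitz graph, so its $k$-dimensional measure is at most $C$. Let $D^E(z)$ and $D^F(z)$ be the exponential images of the balls of radius $r/2$ in $E(z)$ and $F(z)$.

Choose $\gamma>0$ and a continuous function $\xi$ with
$$
\log\|Df_0|_F\|+2\gamma<\xi<-\log\|(Df_0|_E)^{-1}\|-2\gamma\quad\text{on }K_0 .
$$
Let two distinct orbits stay $r$-close to each other and to an orbit $z$ during $[s,t]$, where $s<t$. Let $d_s,d_t$ be their distances, and put $\xi_{s,t}=\sum_{s\le i<t}\xi(z_i)$. Domination gives
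\begin{align}
\text{horizontal at }s&\ \Rightarrow\ \text{not vertical at }t,\quad d_t\ge C^{-1}e^{\xi_{s,t}+\gamma(t-s)}d_s;\label{hor}\\
\text{vertical at }t&\ \Rightarrow\ \text{not horizontal at }s,\quad d_t\le Ce^{\xi_{s,t}-\gamma(t-s)}d_s.\label{ver}
\end{align}
The same holds for tangent vectors. Finally let $J(x)=\|\wedge^kD(g_{n-1}\cdots g_0)(x_0)\|$. Up to a factor $C$, this is the Jacobian on any horizontal $k$-plane, and it is multiplicative under concatenation. There is $\chi>0$ such that $J(x)\ge C^{-1}e^{\chi n}$.

\section{Gibbs states}\label{gibbs}

\subsection{Covering numbers}
Fix $\bg$ and $n\ge1$. Two distinct orbits \emph{conflict} if they are horizontal at time $0$ and vertical at time $n$. For a bounded function $u\ge0$ on orbits, define
$$
Z(u)=\inf\Big\{\sum_i a_i:\ u/J\le\sum_i a_i1_{\mathcal S_i}\Big\},
$$
where the sums are finite, $a_i\ge0$, and no $\mathcal S_i$ contains a conflict.

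\begin{lemma}\label{Z}
The function $Z$ is monotone and sublinear, and $Z(1)\le e^{Cn}$. Moreover:
\begin{enumerate}
\item $Z(u\otimes u')\le CZ(u)Z(u')$ under concatenation.
\item If the orbits with $u\neq0$ stay pairwise $r$-close, then $Z(u)\le Ce^{-\chi n}\sup u$.
\item If $\Gamma$ is a pairwise horizontal subset of a $k$-dimensional submanifold tangent to horizontal vectors, then $\int_\Gamma u\le CZ(u)$. Hence $\int u\,{\rm d}\Leb\le CZ(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $M$ into finitely many cells of diameter at most $r$. Two points of a cell are horizontal or vertical. So concatenating two conflict-free sets, with the junction in a given cell, gives a conflict-free set. This proves (1). Item (2) follows from \eqref{hor}, and the bound on $Z(1)$ follows by fixing an itinerary. For (3), the orbits of $\mathcal S_i$ that start in $\Gamma$ and end in a given cell have pairwise horizontal endpoints. These endpoints have $k$-dimensional measure at most $C$. Change variables to time $n$.
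\end{proof}

These notions are symmetric under time reversal. Reversal exchanges horizontal and vertical and divides $J$ by the total Jacobian. Dividing $u$ by the same Jacobian preserves $u/J$, $Z(u)$ and $\int u\,{\rm d}\Leb$.

\subsection{Pressure}
For $f\in\U$, a compact set $W$ and $\phi\in C(M)$, put
$$
P(f,W,\phi)=\lim_{n\to\infty}\frac1n\log\ \inf_{\V,\,V}\ \sup_{\bg\in\V^n}Z(1_Ve^{S_n\phi}),
$$
where $\V$ and $V$ range over the neighborhoods of $f$ and $W$. By Lemma \ref{Z}(1), the limit exists and is upper semicontinuous in $(f,W)$. Also, if $P(f,W,\phi)<\alpha$, there are $\V$, $V$ and a constant $C'$ such that $Z(1_Ve^{S_n\phi})\le C'e^{\alpha n}$ for all $n$ and all $\bg\in\V^n$.

Sublinearity gives $Z(\sqrt{uu'})^2\le Z(u)Z(u')$, so $P$ is convex in $\phi$. It is monotone, commutes with adding constants, ignores coboundaries, and depends only on $\phi|_W$. By convex duality,
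\begin{equation}\label{dual}
P(f,W,\phi)=\max_\mu\big(\mu(\phi)+\mathcal I(\mu)\big),\qquad \mathcal I(\mu)=\inf_\phi\big(P(f,W,\phi)-\mu(\phi)\big),
\end{equation}
where $\mu$ ranges over the invariant probability measures on $W$. The set of \emph{Gibbs states} is $\G(f,W)=\{\mu:\mathcal I(\mu)\ge0\}$. It is compact, convex, increasing in $W$, and upper semicontinuous in $(f,W)$.

\begin{lemma}\label{G}
\begin{enumerate}
\item For Lebesgue almost every $x$ with $\omega(x,f)\subset W$, we have $\mathscr M(x,f)\subset\G(f,W)$.
\item If $P(f,W,0)\le0$ and $\mu(\psi)<0$ for all $\mu\in\G(f,W)$, then $P(f,W,s\psi)<0$ for small $s>0$.
\item If $P(f,W,0)\le0$, then almost every ergodic component $\nu$ of any $\mu\in\G(f,W)$ belongs to $\G(f,\supp\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P(f,W,\phi)<0$, Lemma \ref{Z}(3) and the Borel--Cantelli lemma give $\limsup\frac1nS_n\phi(x)\le0$ for almost every such $x$. Countably many $\phi$ give (1). In (2) we have $\mathcal I\le0$, so the claim follows from \eqref{dual} and compactness.

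Suppose (3) fails. By separability there are $W'\subset W$, $\phi$, and a set of components $\nu$ of weight $a>0$, with $\supp\nu\subset W'$ and $\nu(\phi)>0>P(f,W',\phi)$. Choose $c>0$ and an open $V\supset W'$ with $Z(1_Ve^{S_n\phi})\le C'e^{-cn}$ for sequences near $f$. For large $n$, take a continuous $\zeta_n:M\to[0,1]$ with $\mu(\zeta_n)\ge a/2$, supported on the points whose orbit of length $n$ lies in $V$ and has $S_n\phi>0$. For sequences near $f$ and orbits near $W$,
$$
Z(e^{cn\zeta_n(x_0)})\le Z(1)+e^{cn}Z(1_Ve^{S_n\phi})\le e^{o(n)}.
$$
A Birkhoff sum of $c\zeta_n$ is at most the largest, over the residue classes modulo $n$, of the sum of $cn\zeta_n$ along the class. Lemma \ref{Z}(1) then gives $P(f,W,c\zeta_n)\le o(1)$. This contradicts $\mu(c\zeta_n)\ge ca/2$.
\end{proof}

\subsection{Two theorems on Gibbs states}
We call $f\in\U$ \emph{regular} if
\begin{itemize}
\item[(R1)] $P(f,W,0)\le0$ for every $W$;
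\item[(R2)] $h_\mu(f)\ge\int\log|\det Df|_{E'}|\,{\rm d}\mu$ whenever $\mu$ is an ergodic Gibbs state and $E'\oplus_\succ F'$ is a dominated splitting on its support.
\end{itemize}
For regular $f$, Lemma \ref{G}(3) shows that being a Gibbs state does not depend on the set $W$ containing the support. By (R2), ergodic Gibbs states have positive entropy.

\begin{theorem}\label{reg}
Regular diffeomorphisms are residual in $\U$, and residual in $\U\cap\Diff^2(M)$ for the $C^2$ topology.
\end{theorem}

Let $K$ be a compact invariant set of $f$ with a dominated splitting $E_1\oplus_\succ\dots\oplus_\succ E_l$ of type $\{p_1,\dots,p_{l-1}\}$. Put $p_0=0$ and $p_l=d$. For a linear map $B$ let $\sigma_p(B)=\log\|\wedge^pB\|$, and let $p\mapsto\bar\sigma_p(B)$ be the piecewise linear interpolation of its values at the $p_j$. Define
$$
\Lambda_j=\sigma_{p_j}-\sigma_{p_{j-1}},\qquad \dft=\sum_p(\sigma_p-\bar\sigma_p)\ge0 .
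$$
Along orbits near $K$ of maps near $f$, each $\sigma_{p_j}$ is additive up to a constant. So each $\Phi\in\{\dft,\pm\Lambda_j\}$ is subadditive up to a constant, and
$$
\Phi(g,\nu)=\lim_{n\to\infty}\frac1n\int\Phi(Dg^n)\,{\rm d}\nu
$$
is upper semicontinuous. For ergodic $\nu$, the number $\Lambda_j(g,\nu)$ is the sum of the exponents along $E_j$. We have $\dft(g,\nu)=0$ exactly when each $E_j$ carries a single exponent.

\begin{theorem}\label{pert}
Let $f$ be regular, with countably many periodic points. Assume one of the following.
\begin{itemize}
\item[(a)] $\Phi=\Lambda_j$, or $\Phi=-\Lambda_j$ with $j\ge2$, and $\Phi(f,\cdot)\le0$ on $\G(f,K)$. Put $a_*=0$.
\item[(b)] $\Phi=\dft$ and $\Phi(f,\cdot)\le\Delta$ on $\G(f,K)$, where $\Delta>0$. No ergodic Gibbs state in $K$ has a finer dominated splitting on its support. Put $a_*=(1-d^{-5})\Delta$.
\end{itemize}
Then for every $\eps>0$ there are a compact neighborhood $W$ of $K$ and diffeomorphisms $g$, $\eps$-close to $f$ in the $C^1$ topology and arbitrarily $C^0$-close to $f$, such that $\Phi(g,\cdot)<a_*$ on $\G(g,W)$.
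\end{theorem}

\section{Proof of Theorem \ref{C}}\label{pC}

Fix a countable family of compact sets containing a basis of neighborhoods of each compact subset of ${\rm int}\,W_0$. A generic $f\in\U$ is regular, satisfies (G1)--(G6), and is a continuity point of $g\mapsto\G(g,W)$ for every $W$ in this family.

\subsection{Good measures}\label{good}
Let $\mu$ be a good measure of such an $f$, and let $U$ be a small compact neighborhood of its support. Fix $a>0$ small compared with the exponents of $\mu$, and then a small $\kappa>0$. For large $\ell$ there is an open set $G$ with $\mu(G)>1-\kappa/100$, on whose closure $Df^\ell$ expands $E^+$ and contracts $E^-$ by the factor $e^{2a\ell}$.

For $g$ near $f$, the \emph{block} $B_g$ is the set of $x\in\Inv(g,U)$ such that, for every $n$, a proportion at least $1-\kappa$ of the points $g^{i\ell}(x)$ lies in $\overline G$, both for $0\le i<n$ and for $-n\le i<0$. It is compact and upper semicontinuous in $g$. By the maximal inequality, $\nu(B_g)>0.9$ for every $g$-invariant $\nu$ on $U$ close to $\mu$. By domination, the points of $B_g$ have stable and unstable discs of a uniform radius $\delta$, depending continuously on $(g,x)$; see \cite{ABC}. Fix $\delta'\ll\delta$, so that the unstable and stable discs of block points within $2\delta'$ of each other cross transversely.

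If $\nu,\nu'$ are probability measures close enough to $\mu$, and $\nu(A),\nu'(A')\ge0.9$, then
\begin{equation}\label{overlap}
\nu\{x\in A:\ d(x,A')<\delta'\}\ge1/2 .
\end{equation}
By (G1), take a periodic orbit $O$ close to $\mu$ and to its support. By \eqref{overlap}, every ergodic measure of $g$ on $U$ close to $\mu$ is homoclinically related to the continuation $O_g$. Applied to periodic orbits converging to $\mu$, this gives $\supp\mu\subset H(O)$.

\begin{lemma}\label{unique}
Let $\mu$ be a good Gibbs state of a generic $f$.
\begin{enumerate}
\item Every regular $C^2$ map $g$ which is $C^1$-close enough to $f$ has an ergodic SRB measure close to $\mu$ and supported close to $\supp\mu$.
\item $\supp\mu=H(O)$, and this is a quasi-attractor.
\item There is no other good Gibbs state in $H(O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a small neighborhood of $\supp\mu$ in the countable family. By continuity, $\G(g,W)$ contains a measure close to $\mu$. Since $\mu$ is ergodic, most components $\nu$ of this measure are close to $\mu$. They are hyperbolic, and they are Gibbs states by Lemma \ref{G}(3). By (R2) and Ruelle's inequality they satisfy the entropy formula, so they are SRB measures \cite{LY}. This proves (1).

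The support of $\nu$ contains an unstable disc crossing $W^s(O_g)$, hence it contains $W^u(O_g)$. By Theorem \ref{reg} we may let $g\to f$, and we get $W^u(O)\subset W$. As $W$ is arbitrary, $\overline{W^u(O)}\subset\supp\mu\subset H(O)$. Now (2) follows from (G2).

For (3) we use the argument of \cite{HHTU}. Let $\mu'$ be another good Gibbs state in the class, with orbit $O'$. By symmetry assume that the index of $O$ is at least that of $O'$. Let $\nu,\nu'$ be given by (1) for the same $g$. By (G3), a typical unstable manifold of $\nu$ meets $W^s(O'_g)$ transversely. By the inclination lemma, it contains an open set foliated by discs that cross the stable discs of a positive measure subset of $\mathcal B(\nu',g)$ in an unstable disc of $\nu'$. By absolute continuity and Fubini's theorem, it meets $\mathcal B(\nu',g)$ in positive measure. Thus $\nu=\nu'$. Letting $g\to f$ gives $\mu=\mu'$.
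\end{proof}

\subsection{All ergodic Gibbs states are good}

\begin{proposition}\label{allgood}
For generic $f\in\U$, every ergodic Gibbs state is good.
\end{proposition}

\begin{proof}
We prove this for the states whose support has a dominated splitting of type $\tau\ni k$, by descending induction on $\tau$. Fix $W$ in the countable family. We work in the open set of maps $g$ for which $\Inv(g,W)$ has a dominated splitting of type $\tau$.

A \emph{piece} of $g$ is a non-empty intersection of $\Inv(g,W)$ with a chain class. It is \emph{coarse} if it has no finer dominated splitting. Let $\Delta(g)$ be the supremum of $\dft(g,\cdot)$ over the Gibbs states of the coarse pieces. For a coarse piece $K$, let $N(g,K)$ be the number of $j$ such that $\Lambda_j(g,\cdot)$ vanishes somewhere on $\G(g,K)$. Let $N(g)$ be the maximum of these numbers. Empty suprema are zero. A Hausdorff limit of coarse pieces lies in a coarse piece, so $\Delta$ and $N$ are upper semicontinuous.

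Let $f$ be a generic continuity point of both. It suffices to prove $\Delta(f)=N(f)=0$. Indeed, the ergodic Gibbs states of the coarse pieces are then good, and the others are good by induction.

Perturbations for different pieces can be combined. Suppose that each piece $K$ is given a neighborhood $W_K$, and maps $g_K$ that are $\eps$-close to $f$ in $C^1$ and arbitrarily close in $C^0$. By Conley's theorem, the union of the pieces splits into finitely many disjoint compact unions of pieces, each interior to some $W_K$. Glue the corresponding $g_K$ by bump functions, on disjoint neighborhoods. The resulting map $g$ is $C\eps$-close to $f$. If it is $C^0$-close enough, each piece of $g$ lies in an open subset of some $W_K$ on which $g=g_K$. For a piece which is not coarse we always take $g_K=f$, with $W_K$ so small that the finer splitting extends.

Suppose $\Delta(f)>0$. An ergodic Gibbs state in a coarse piece has no finer splitting on its support. Otherwise it would be good by induction, and by Lemma \ref{unique} its support would contain the piece. So Theorem \ref{pert}(b) applies to each coarse piece. We obtain $g$ arbitrarily close to $f$ with $\Delta(g)\le(1-d^{-5})\Delta(f)$, contradicting continuity.

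So $\Delta(f)=0$. Let $K$ be coarse with $N(f,K)>0$. Each ergodic Gibbs state in $K$ either is good or has $\Lambda_j=0$ for some $j$. At most one is good, so the second case occurs. Let $j_-\le j_+$ be the extreme values of $j$ which occur. Then $j_-\ge2$, because $\Lambda_1>0$ by volume expansion. The ergodic states which are not good satisfy $\Lambda_{j_-}\ge0\ge\Lambda_{j_+}$. The good one, if present, satisfies $\Lambda_{j_-}>0$ or $\Lambda_{j_+}<0$. Hence Theorem \ref{pert}(a) applies to $-\Lambda_{j_-}$ or to $\Lambda_{j_+}$, and removes that index from the count. By semicontinuity no new index appears if $\eps$ and $W_K$ are small. If $N(f)>0$, we obtain $g$ arbitrarily close to $f$ with $N(g)<N(f)$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{allgood} and Lemma \ref{unique}, the ergodic Gibbs states in $K$ are good and their supports are distinct quasi-attractors. Suppose that distinct ones $\mu_n$ converge to $\mu$. Along a subsequence their supports converge into one chain class. So $\mu$ is the unique Gibbs state of this class, and the class is its support. By \S\ref{good}, periodic orbits close to $\mu_n$ are homoclinically related to $O$ for large $n$. Then $\mu_n$ lies in $H(O)$, which is absurd.

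So $\G(f,K)$ is the convex hull of finitely many good measures $\mu_1,\dots,\mu_s$. Take small disjoint trapping neighborhoods $U_i$ of their supports. By Lemma \ref{G}(1) and semicontinuity, the limit measures of almost every $x$ in the statement are close to this convex hull. So the orbit of $x$ enters some $U_i$ and stays there. Its limit measures are then close to $\mu_i$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{pAB}

Let $f$ be generic, let $\mu$ be one of the measures of Theorem \ref{C}, and keep the notation of \S\ref{good}. For $g$ near $f$, let $X_g$ be the set of points whose limit measures and limit set are close to $\mu$ and to its support.

For $x\in X_g$, consider the times $n$ at which the backward condition defining $B_g$ holds along the past orbit of $g^n(x)$ in $U$. By Pliss' lemma they have lower density greater than $0.9$. They are hyperbolic times for $g^\ell$, in the sense of \cite{ABV}. At such a time, if it is large, the image of any given disc through $x$ tangent to the $E^+$-cone contains a disc of radius $\delta$ centered at $g^n(x)$. By \eqref{overlap},
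\begin{equation}\label{times}
\text{infinitely many of these times satisfy }\ d(g^n(x),O_g\cap B_g)<\delta'.
\end{equation}
The corresponding discs cross $W^s(O_g)$ transversely.

\begin{proposition}\label{srb}
If $g$ is $C^2$ and $C^1$-close to $f$, it has an ergodic hyperbolic SRB measure $\nu$ whose basin contains almost every point of $X_g$ and whose support contains $W^u(O_g)$.
\end{proposition}

\begin{proof}
Take regular maps $g_n\to g$ in the $C^2$ topology, and SRB measures $\nu_n\to\nu_\infty$ from Lemma \ref{unique}(1). Let $A_n$ be the set of points of $B_{g_n}$ within $\delta'$ of $O_{g_n}\cap B_{g_n}$, so that $\nu_n(A_n)\ge1/2$. Let $D_x$ be the unstable disc of radius $\delta'$ at $x$, and put $\theta_n=\int_{A_n}\Leb_{D_x}{\rm d}\nu_n(x)$. On the unstable discs of block points, the conditional densities of $\nu_n$ have uniformly bounded distortion. Fubini's theorem on unstable leaves then gives $\theta_n\le C'\nu_n$. It also shows that the points $x\in A_n$ with $\Leb_{D_x}(B_{g_n})<c$ have $\nu_n$-measure at most $C'c$. Hence $\theta_n(B_{g_n})$ is bounded below.

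In the limit we obtain $\theta=\int\Leb_{D_x}{\rm d}\alpha(x)\le C'\nu_\infty$ with $\theta(B_g)>0$. Here $\alpha$ is carried by block points within $\delta'$ of $O_g\cap B_g$. Past averages are constant on $D_x$. So by Birkhoff's theorem, for $\alpha$-almost every $x$, almost every point of $D_x$ lies in the basin of one ergodic measure. If $\Leb_{D_x}(B_g)>0$, this basin has positive Lebesgue measure, by absolute continuity of the stable discs. So only countably many such measures occur, and one of them, $\nu$, has $\theta(\mathcal B(\nu,g)\cap B_g)>0$. The restriction of $\theta$ to this basin is at most $C'\nu$. Thus $\nu$ is a hyperbolic SRB measure. Its support contains a disc crossing $W^s(O_g)$, and therefore contains $W^u(O_g)$.

The manifold $W^u(O_g)$ crosses the stable discs just used. By the inclination lemma and absolute continuity, every disc from \eqref{times}, if it is an iterate of a $C^2$ disc, has a definite proportion of its measure in $\mathcal B(\nu,g)$. Suppose that $X_g\setminus\mathcal B(\nu,g)$ has positive measure. Then it has positive measure in some $C^2$ disc tangent to the $E^+$-cone. By the density lemma at hyperbolic times (\cite[Lemma 5.4]{AP}, in the form used in \cite[\S5.3]{MC}), this invariant set fills a proportion arbitrarily close to one of some disc from \eqref{times}. This is a contradiction.
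\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $f\in\mathcal E(M)$ be generic. For $g$ near $f$, every chain class lies near one of the finitely many sinks and volume expanding sets of $f$. By Theorem \ref{C}, almost every point belongs to the basin of one of these sinks or to one of finitely many sets $X_g$. Each $X_g$ contains almost every point of a trapping region. Apply Proposition \ref{srb}, and take the union of the resulting neighborhoods of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Having a proper trapping region is an open property. Consider an open set of maps without one, and a generic $f$ in it. By (G2) and (G4), $M$ is a homoclinic class, volume expanding for both $f$ and $f^{-1}$. Theorem \ref{C} gives a single measure $\mu$, and $X_g$ has full measure for every $g$ near $f$. By \eqref{times}, every non-empty open set contains a disc that crosses $W^s(O_g)$ transversely. The same argument for $f^{-1}$ gives a periodic orbit $O'$ such that $W^u(O'_g)$ is dense for every $g$ near $f$.

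We claim that, after a small perturbation, $W^u(O'_g)\subset\overline{W^u(O_g)}$ holds on an open set of maps $g$. If the index of $O$ is at least that of $O'$, this follows from (G3). Otherwise, by (G3) and finitely many successive perturbations, it suffices to treat consecutive indices. Let $\Sigma$ be the blender-horseshoe given by (G6). Its defining property provides a $C^1$ open family of discs, of dimension $\dim W^s(O')$, each of which meets $W^u(\Sigma_g)$ for all $g$ near $f$. This family contains the local strong stable manifold of any periodic point $q\in\Sigma$ other than the two reference saddles.

By the connecting lemma we can perturb so that $W^s(O')$ meets $W^u(q)$, in general position. Backward iterates of $W^s(O')$ then accumulate on the strong stable manifold of $q$. So $W^s(O')$ contains a disc of the family, and this is an open condition. An open set meeting $W^u(O'_g)$ has a backward iterate containing a disc of the family. It therefore meets $W^u(\Sigma_g)\subset\overline{W^u(O_g)}$. The claim follows.

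Thus $W^u(O_g)$ is dense on an open set of maps arbitrarily close to $f$. Let $V,V'$ be non-empty open sets. By (G5) and the inclination lemma, for all large $n$ the set $g^n(V)$ comes close to a given point of $W^u(O_g)\cap V'$. So $g$ is topologically mixing. The second assertion is Proposition \ref{srb}.
\end{proof}

\section{From discs to covering numbers}\label{discs}

Throughout, $\|\phi\|\le\chi/2$. Let $\osc(b)$ be the largest oscillation of $\phi$ and of the $Dg_t^{\pm1}$ on balls of radius $e^{-b}$. Put $w=e^{S_n\phi}/J$. By domination, on two orbits that stay $e^{-b}$-close the values of $w$ differ by a factor at most $Ce^{C\osc(b)n}$.

\subsection{Runs and test integrals}
Put $C_0=4\|\xi\|+1$. An orbit is an \emph{$E$-run} with parameter $b$ if $\xi_{s,t}\ge-\gamma(t-s)/2-C_0b$ for all $s<t$. It is an \emph{$F$-run} if $\xi_{s,t}\le\gamma(t-s)/2+C_0b$ for all $s<t$.

\begin{lemma}\label{runs}
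Given $Q\ge2$ and $\eta>0$, there is $R$ with the following property. Let $b_i=Q^ib_0$. For every orbit of length $b_R$ there is $i<R$ such that all but a proportion $\eta$ of its consecutive segments of length $b_{i+1}$ are $E$-runs or $F$-runs with parameter $b_i$. This holds even with $C_0/2$ in place of $C_0$.
\end{lemma}

\begin{proof}
The averages of $\xi$ over the segments of length $b_i$ form a bounded reversed martingale in $i$. So for some $i$, the mean square difference between levels $i$ and $i+1$ is at most $\|\xi\|^2/R<\eta\gamma^2/(4Q)$. Then, in all but a proportion $\eta$ of the long segments, all $Q$ short averages are within $\gamma/2$ of the long average. Such a segment is an $E$-run or an $F$-run, according to the sign of its average.
\end{proof}

Let $A,B$ be large constants, fixed in the next proof. Fix a finite family of closed balls of radius $r/4$ whose concentric halves cover $M$. Given $m$, put $N=Am$. Choose $z$ in a fixed maximal $e^{-BN}$-separated subset of $W_0$, and balls $B_{-N},\dots,B_0$ of the family. The corresponding \emph{test disc} is
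$$
\Gamma=\{x_0:\ x_{-N}\in D^E(z),\ x_t\in B_t\cap W_0\text{ for }-N\le t\le0\}.
$$
It is pairwise horizontal. The \emph{test integrals} of length $m$ for $W$ are the numbers $\int_\Gamma1_We^{S_m\phi}$ and their analogues in reversed time, for any choice of the time origin. For each origin there are at most $e^{CN}$ of them. They are upper semicontinuous in $\bg$.

A set of orbits is \emph{forward rigid} if any two members that are horizontal at the initial time stay $r/2$-close. It is \emph{backward rigid} if any two members that are vertical at the final time stay $r/2$-close. Rigid sets are conflict-free. Using only them in the definition of $Z$ gives numbers $Z^+,Z^-\ge Z$, with $Z^\pm(1)\le e^{Cn}$.

\subsection{Random selection}

\begin{proposition}\label{select}
Let $W\Subset W'$ and $\eta>0$. There is $Q_1$ such that the following holds when $b$ is large and $\osc(b)$ is small. Put $m=Q_1b$, $Q=AQ_1^2$ and $n=Qb$. Suppose that all test integrals of length $m$ for $W'$ are at most $e^{\alpha m}$, where $|\alpha|\le C$. Then, for runs of length $n$ with parameter $b$,
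$$
Z^+(1_{E\text{-runs}}1_We^{S_n\phi})\le e^{(\alpha+\eta)n},\qquad Z^-(1_{F\text{-runs}}1_We^{S_n\phi})\le e^{(\alpha+\eta)n}.
$$
\end{proposition}

\begin{proof}
By symmetry we treat $E$-runs in $W$. Put $\delta=e^{-C_1b}$, with $C_1$ large compared with $C_0$ and $\log L$. Partition $M$ into at most $C\delta^{-2d}$ sets of diameter at most $\delta^2$, so that each ball of radius $\delta^2$ meets at most $C$ of them. The \emph{label} of an orbit on an interval with endpoints in $b\mathbb Z$ lists the sets visited at the multiples of $b$. Orbits with the same label stay $\delta$-close. An interval of length $N$ has at most $e^{CN}$ labels. Let $w(\lambda)$ be the supremum of $w$ on the label $\lambda$.

Fix a run $x$ and a block of length $m$ preceded by at least $N$ steps. Shift time so that this block is $[0,m]$. A run $y$ is a \emph{neighbor} of $x$ if it has the same label on $[-N,0]$ and is horizontal to $x$ at time $-N$. We claim that the labels $\lambda$ of the neighbors on $[0,m]$ satisfy
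\begin{equation}\label{degree}
\sum_\lambda w(\lambda)\le\Sigma:=e^{(\alpha+\eta/2)m}.
\end{equation}

Choose a test disc $\Gamma$ with $z=z_{-N}$ within $e^{-BN}$ of $x_{-N}$, and with $x_t$ in the half of $B_t$. For large $B$, the orbit of $z$ stays $\delta$-close to $x$ up to time $0$. By \eqref{hor}, horizontal curves near an $E$-run are expanded by at most $Ce^{C_0b}$ under backward iteration. Hence $\Gamma$ contains the intrinsic ball of radius $\delta^{1/2}$ about $z_0$, and the backward orbit of this ball stays $\delta^{1/4}$-close to $x$.

Let $y$ be a neighbor, and let $y'_0$ be the intersection of this ball with $D^F(y_0)$. Apply \eqref{ver} to $(y,y')$, and \eqref{hor} to $(x,y)$ and $(z,y')$. This gives
$$
d(y_0,y'_0)\le Ce^{\xi_{-N,0}-\gamma N}d(y_{-N},y'_{-N})\le Ce^{-2\gamma N}+e^{(C-B)N}.
$$
We fix $B$ and $A$ so large that this forces $y'$ to stay $\delta^3$-close to $y$ on $[0,m]$. Since $y$ is an $E$-run, there is $\Gamma_y\subset\Gamma$ which is mapped in $m$ steps onto an intrinsic ball of radius $\delta^3$ about $y'_m$, and whose orbits stay $\delta^2$-close to $y$. These orbits lie in $W'$. If $\lambda$ is the label of $y$, then
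$$
w(\lambda)\le C\delta^{-3k}e^{C\osc(b)m}\int_{\Gamma_y}e^{S_m\phi}.
$$
Choose one $y$ for each label. A point of $\Gamma$ lies in at most $C^{Q_1+1}$ of the sets $\Gamma_y$. Summing gives \eqref{degree}, if $Q_1$ is large, $b$ is large and $\osc(b)$ is small.

Now divide the whole run into blocks of length $m$. Choose a label for the first $N$ steps uniformly at random. In each later block, select each label $\lambda$ of a run independently, with probability $w(\lambda)/(2\Sigma)$. Let $\mathcal S$ be the set of runs $x$ which have the chosen initial label and such that, in each later block, the label of $x$ is selected and no other label of a neighbor of $x$ is selected. If $\lambda_j$ are the labels of $x$ on these blocks, \eqref{degree} gives
$$
\mathbb P(x\in\mathcal S)\ge e^{-CN}\prod_j\frac{w(\lambda_j)}{4\Sigma}.
$$
If $x,y\in\mathcal S$ are horizontal at the initial time, induction shows that $y$ is a neighbor of $x$ at each block and has the same label there. So $\mathcal S$ is forward rigid. Averaging $1_{\mathcal S}$ bounds $Z^+$ by $e^{CN}(C\Sigma)^{(n-N)/m}$. Since $n=Q_1N$, this is at most $e^{(\alpha+\eta)n}$ for large $Q_1$ and $b$.
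\end{proof}

\begin{corollary}\label{cover}
Let $R$ be given by Lemma \ref{runs}, and suppose that the hypotheses of Proposition \ref{select} hold for $b=b_0,\dots,b_{R-1}$. If $b_0$ is large, then $Z(1_We^{S_n\phi})\le e^{(\alpha+C\eta)n}$ for $n=b_R$.
\end{corollary}

\begin{proof}
A \emph{pattern} records the level $i$ of Lemma \ref{runs} and, for each segment, whether it is an $E$-run, an $F$-run or exceptional. The numbers of patterns and of segments do not depend on $b_0$. For each pattern use Lemma \ref{Z}(1), with Proposition \ref{select} on the runs and the trivial bound on the exceptional segments.
\end{proof}

\section{Proof of Theorem \ref{reg}}\label{preg}

\subsection{Random perturbations}
Embed $M$ in a Euclidean space, with nearest point projection $\pi$. Let $\{z_i\}$ be a maximal $\rho$-separated set. Let $\beta_i$ be rescaled bump functions, equal to $1$ on $B(z_i,2\rho)$ and supported in $B(z_i,3\rho)$. A \emph{layer} of scale $\rho$ is the random diffeomorphism
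$$
h(x)=\pi\Big(x+\rho^3\sum_i\beta_i(x)\omega_i\Big),
$$
where the $\omega_i$ are independent and uniform in the unit ball. It is $C\rho$-close to the identity in $C^2$. Near $x$, the maps $h^{\pm1}$ depend only on the $\omega_i$ with $d(z_i,x)\le4\rho$. Let $z_i$ be a nearest point to $x$. Given all parameters except $\omega_i$, each of $h^{\pm1}(x)$ has density at most $C\rho^{-3d}$.

Put $\cL_n(g,W,\phi)=\int1_We^{S_n\phi}\,{\rm d}\Leb$.

\begin{proposition}\label{unif}
Let $W\Subset W'$ and $\eta>0$. There are a finite set $\Theta\subset[1,\infty)$ and a constant $R_1$ with the following property. Let $h$ be a composition of independent layers of scales $e^{-\theta\ell}$, $\theta\in\Theta$, and let $g=h\circ f'$ take values in $\U$. Let $\|\phi\|\le\chi/2$ and $\alpha_0\ge-\chi/4$. Suppose that $\ell$ is large and that $\osc(\ell)$ is small for $(f',\phi)$. Then, with probability at least $1-e^{-\ell}$,
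$$
\cL_n(g,W',\phi)\le e^{\alpha_0n}\ \text{ for all }n\in[\ell,R_1\ell]\quad\Longrightarrow\quad P(g,W,\phi)\le\alpha_0+\eta .
$$
\end{proposition}

The proof repeats the following step.

\begin{lemma}\label{kick}
Given $\eta>0$, there are $\theta,c>0$ and $R_2$ with the following property. Let $m$ be large with $m\ge R_2n_0$. Let $g=g'\circ h\circ g''$ take values in $\U$, where $h$ is a layer of scale $\rho=e^{-\theta m}$ and $g',g''$ are fixed, with bounded bi-Lipschitz constants. Let $\alpha\ge\alpha_0+\eta$ with $\alpha_0\ge-\chi/4$ and $\alpha\le C$. Outside an event of probability $e^{-m}$, the two bounds
\begin{equation}\label{apriori}
Z(1_We^{S_t\phi})\le e^{Cn_0+\alpha t}\ \text{ for all }t,\qquad\cL_{m-1}(g,W,\phi)\le e^{\alpha_0m}
\end{equation}
imply that all test integrals of length $m$ for $W$ are at most $e^{(\alpha-c)m}$.
\end{lemma}

\begin{proof}
By symmetry we treat forward test integrals. Put $\theta=\eta/(20d)$ and $T=\lfloor\log(1/\rho)/(50\log L)\rfloor$. Choose $c\le\eta/4$ with $\chi T/4\ge3cm$, and $R_2$ with $Cn_0\le cm$. Fix a test disc, and regard its integral $I$ as the mass of a measure $\nu$ on orbits $(x_{-N},\dots,x_m)$. Fix a large integer $q$. Call a $q$-tuple of orbits \emph{free} if each point $x^j_0$ is at distance greater than $C\rho$ from every $x^{j'}_t$ with $(j',t)\ne(j,0)$.

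\smallskip
\emph{Most tuples are free.} Assume \eqref{apriori} and $I>e^{(\alpha-c)m}$. Suppose that, on a given interval of length $T$ in $[0,m]$, the points are prescribed to lie in given sets of diameter at most $r$. By Lemma \ref{Z}, this event has $\nu$-mass at most
$$
e^{Cn_0+\alpha(m-T)-\chi T/2}\le e^{Cn_0+\alpha m-\chi T/4}\le e^{-cm}I .
$$
Each failure of freeness prescribes such an interval. If $x^j_0$ is $C\rho$-close to a point of another orbit, condition on that orbit; then $[0,T]$ is prescribed. Suppose instead that $d(x_0,x_t)\le C\rho$ on a single orbit. Recall that the past is prescribed by the balls $B_s$.
\begin{itemize}
\item If $t>2T$, the orbit on $[t-T,t]$ follows the orbit on $[-T,0]$.
\item If $t<-2T$, the orbit on $[0,T]$ follows the orbit on $[t,t+T]$.
\item If $0<|t|\le2T$, the orbit is almost periodic on $[-2T,T]$, and $[0,T]$ again repeats the past.
\end{itemize}
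There are at most $q^2(N+m+1)$ such events. So the free tuples have mass $I_q\ge I^q/2$ for $\nu^{\otimes q}$.

\smallskip
\emph{Free tuples have small expected mass.} Sort them by the indices $i_j$ of the points $z_i$ nearest to $g''(x^j_0)$. There are at most $(C\rho^{-d})^q$ choices. Fix one, and condition on all other parameters. In a free tuple, $\omega_{i_j}$ acts only on the step from $x^j_0$ to $x^j_1$. So the admissible points $x^j_0$ form a known set of $k$-dimensional measure at most $C$. Given these points, the $x^j_1$ are independent, with densities at most $C\rho^{-3d}$.

The weight of the remaining steps, restricted to orbits on which none of $\omega_{i_1},\dots,\omega_{i_q}$ acts, is a known function $v(x_1)$. Whatever these parameters are, $\int v\,{\rm d}\Leb\le\cL_{m-1}$. So either \eqref{apriori} fails for all their values, or $\int v\,{\rm d}\Leb\le e^{\alpha_0m}$. Therefore
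$$
\mathbb E\big(I_q\,1_{\eqref{apriori}}\big)\le(\rho^{-5d}e^{\alpha_0m})^q .
$$
By Markov's inequality, the probability that \eqref{apriori} holds and $I>e^{(\alpha-c)m}$ is at most $2e^{-q\eta m/2}$. There are at most $e^{CAm}$ test integrals, so a large $q$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unif}]
Take $c$ from Lemma \ref{kick}, and compact sets $W'\Supset W_1\Supset W_2\Supset\dots\Supset W$, about $C/c$ in number. The first bound of \eqref{apriori} holds for $W_1$, with $\alpha=C$ and $n_0=\ell$. Suppose that it holds for $W_j$, with some $n_0$ and some $\alpha\ge\alpha_0+\eta$.

Take the parameters of Corollary \ref{cover} for $W_{j+1}\Subset W_j$, with a tolerance much smaller than $c$, and with $b_0$ a large multiple of $n_0$. For each of the lengths $m=Q_1b_i$, include in $h$ a layer of scale $e^{-\theta m}$. Apply Lemma \ref{kick} to this layer, conditioning on the others. Corollary \ref{cover} and Lemma \ref{Z}(1) then give the first bound of \eqref{apriori} for $W_{j+1}$, with $\alpha-c/2$ in place of $\alpha$ and $b_R$ in place of $n_0$.

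After a bounded number of steps, $\alpha<\alpha_0+\eta$. All lengths used are bounded multiples of $\ell$, and the exceptional probabilities sum to at most $e^{-\ell}$. In the last step, the bounds on the finitely many test integrals persist, up to a factor $2$, for all sequences close to $g$. So Corollary \ref{cover} bounds $P(g,W,\phi)$.
\end{proof}

\subsection{Completion of the proof}
Fix $W\Subset W'$, $\|\phi\|\le\chi/2$, $\alpha_0\ge-\chi/4$, $\eta>0$ and $n_0$. Consider the maps $g$ for which $P(g,W,\phi)<\alpha_0+\eta$, or $\cL_n(g,{\rm int}\,W',\phi)>e^{\alpha_0n}$ for some $n\ge n_0$. They form an open set. By Proposition \ref{unif} it is dense, both in the $C^1$ and in the $C^2$ topology. Hence a generic $g$, in either topology, satisfies
\begin{equation}\label{leb}
P(g,W,\phi)\le\max\Big\{-\frac\chi4,\ \limsup_{n\to\infty}\frac1n\log\cL_n(g,W',\phi)\Big\}
\end{equation}
for all $W\Subset W'$ and all $\|\phi\|\le\chi/2$. Taking $\phi=0$ gives (R1).

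Let $\mu$ and $E'$ be as in (R2), and let $W'$ be a small neighborhood of $\supp\mu$. For a set $V$ of measures, let $X_n(V)$ consist of the points that stay in $W'$ for $n$ steps and whose $n$-th empirical measure lies in $V$. Let $\mathcal O$ be the set of measures such that, for each neighborhood $V$, $\Leb(X_n(V))$ does not decay exponentially. This is a compact set of invariant measures.

Suppose $\mu\notin\mathcal O$. Being ergodic, $\mu$ is not in the closed convex hull of $\mathcal O$. So there is $\psi$ with $\mu(\psi)>0$ and $\nu(\psi)<0$ for all $\nu\in\mathcal O$. Then $\cL_n(g,W',s\psi)$ decays exponentially for small $s>0$. By \eqref{leb}, this contradicts the fact that $\mu$ is a Gibbs state. Hence $\mu\in\mathcal O$.

The rest is the usual argument; compare \cite{CYZ}. Put $\lambda=\int\log|\det Dg|_{E'}|\,{\rm d}\mu$ and fix $\eta>0$. Foliating by discs tangent to the $E'$-cone shows that, for small $r'$ and $V$, the $(n,r')$-Bowen balls at points of $X_n(V)$ have measure at most $C'e^{-(\lambda-\eta)n}$. So there are arbitrarily long $(n,r')$-separated sets of cardinality at least $e^{(\lambda-2\eta)n}$, whose empirical measures converge to $\mu$. Misiurewicz's proof of the variational principle gives $h_\mu(g)\ge\lambda-2\eta$. This proves (R2). \qed

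\section{Proof of Theorem \ref{pert}}\label{ppert}

We may take $\eps$ as small as we wish, and it is enough to obtain $C^1$ distance $2\eps$. In particular, $\eps$-perturbations of $Df$ preserve the cone fields of the splitting near $K$.

\subsection{Models}
A \emph{model} of length $n$ at $x$ is a sequence of smooth diffeomorphisms $k_0,\dots,k_{n-1}$ of a cube in $T_xM$, equal to the identity near the boundary, such that
$$
B_t(y)=Df^{t+1}_x\,Dk_t(k_{t-1}\cdots k_0(y))\,(Df_x^t)^{-1}
$$
satisfies $\|B_t(y)-Df(f^t(x))\|<\eps$ for all $y$. We regard the $B_t$ as random matrices, with $y$ uniform in the cube. The \emph{mean} of the model is the expectation of $\Phi(B_{n-1}\cdots B_0)$.

Models can be concatenated adaptively. Let $\Psi$ be a continuous function of $(B_0,\dots,B_{n-1})$. Let $\Psi_t(B_0,\dots,B_{t-1})$ be the infimum of its expectation over all models for the times $t,\dots,n-1$. Then $\Psi_t$ is upper semicontinuous, and
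\begin{equation}\label{concat}
\Psi_s\le\mathbb E(\Psi_t)\quad\text{for every model for the times }s,\dots,t-1 .
\end{equation}
Indeed, divide the image of the cube of this model into small regions on which its matrices and its Jacobian are almost constant. Fill almost all of each region with disjoint homothetic copies of an almost optimal continuation. Homotheties do not change derivatives, and \eqref{concat} follows.

\begin{lemma}\label{model}
There is $a<a_*$ such that, for every ergodic $\nu\in\G(f,K)$, almost every $x$ has models of arbitrarily large length $n$ with mean less than $an$.
\end{lemma}

\begin{proof}
\emph{Case} (a). Let $V_t\subset V'_t$ be the images of $E_1\oplus\dots\oplus E_{j-1}$ and $E_1\oplus\dots\oplus E_j$ under $B_{t-1}\cdots B_0$. Let $H_t\supset H'_t$ be the $Df$-invariant complements of these two bundles at $f^t(x)$. Up to a constant, $\sigma_{p_{j-1}}$ and $\sigma_{p_j}$ are the logarithms of the Jacobians on $V_0$ and $V'_0$, computed modulo $H_n$ and $H'_n$.

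Take uniformly bounded linear coordinates adapted to $V_t\oplus(V'_t\cap H_t)\oplus H'_t$. Let $y_1$ be a coordinate of the first summand, if it is non-zero, and $y_2$ one of the second. At time $t$ use a fixed non-trivial compactly supported diffeomorphism $k$, $C^1$-close to the identity, written in these coordinates.
\begin{itemize}
\item For $\Phi=-\Lambda_j$, let $k$ preserve volume, move only $y_1,y_2$, and have $\partial_1k_1\not\equiv1$. The first Jacobian is multiplied by $\partial_1k_1$, and the second is unchanged.
\item For $\Phi=\Lambda_j$, let $k$ move only $y_2$. The first Jacobian is unchanged, and the second is multiplied by $\partial_2k_2$.
\end{itemize}
Each factor has mean $1$ and is not constant. By Jensen's inequality its logarithm has mean at most $-c$, where $c>0$ is independent of $t$ and $x$. By \eqref{concat}, there is a model with mean at most $\Phi(Df^n_x)-cn+C$. Take $a=-c/2$.

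\smallskip
\emph{Case} (b). Let $\lambda_1\ge\dots\ge\lambda_d$ be the exponents of $\nu$. If $\dft(f,\nu)=0$, use the trivial model. Otherwise there is $p\notin\{p_j\}$ with $\lambda_p-\lambda_{p+1}\ge d^{-3}\dft(f,\nu)$.

We use \cite[Propositions 3.1 and 7.1]{BV}. For every $\eps'>0$ there is $\ell_0$ with the following property. If a splitting $V\oplus V'$ at a point satisfies $\|Df^{\ell_0}|_{V'}\|\,\|(Df^{\ell_0}|_V)^{-1}\|\ge1/2$, then some $\eps'$-perturbation of the $\ell_0$ matrices sends a non-zero vector of $V$ into $Df^{\ell_0}V'$.

It follows that $\supp\nu$ contains a \emph{flexible} orbit segment: for every $p$-plane $V$ at its beginning and every $(d-p)$-plane $V'$ at its end, some $\eps'$-perturbation makes the image of $V$ meet $V'$ non-trivially. Otherwise, limits of pairs of planes along longer and longer segments would give a dominated splitting of $\supp\nu$ with $\dim V=p$. Flexibility is an open condition. Take $\eps'\ll\eps$. By cutting off linear maps, each such perturbation is realized exactly by a model, with probability at least some $\beta>0$.

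Fix a large $N_0$. For almost every $x$ and large $n$, the orbit has $N_0$ disjoint flexible segments within $o(n)$ of the time $n/2$. Treat them in turn. At each one, let $B'$ be the product of all earlier matrices, and $B''$ the unperturbed product after the segment. Let $V$ be the image of the most expanded $p$-plane of $B'$, and $V'$ the most contracted $(d-p)$-plane of $B''$. Attempt to make the image of $V$ meet $V'$, and stop perturbing after the first success.

The singular values of $B'$ and $B''$ are $e^{n\lambda_i/2+o(n)}$. After a success, the product of the leading rank one parts of $\wedge^pB'$ and $\wedge^pB''$ through the segment vanishes. So $\sigma_p$ of the total product is at most
$$
n(\lambda_1+\dots+\lambda_p)-\tfrac n2(\lambda_p-\lambda_{p+1})+o(n).
$$
No $\sigma_i$ increases by more than $o(n)$, and the $\sigma_{p_j}$ change by $o(n)$. By \eqref{concat}, there is a model with mean at most $(1-d^{-4})\Delta n+C(1-\beta)^{N_0}n+o(n)$. Any $a\in((1-d^{-4})\Delta,a_*)$ works.
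\end{proof}

\subsection{The perturbation}
Fix a small $\kappa>0$. The points near $K$ that have a model of length $n\in[1/\kappa,N_1]$ with mean less than $an$ form an open set. By Lemma \ref{model} and compactness, for large $N_1$ there is a continuous $\zeta_0:M\to[0,1]$, equal to $1$ off this set, with $\nu(\zeta_0)<\kappa$ for all $\nu\in\G(f,K)$.

Take $n_1\gg N_1$. Tile the orbit of length $n_1$ of any point $x$ near $K$ greedily by such models, skipping the points which have none. By subadditivity, \eqref{concat} and the law of large numbers, there is a model of length $n_1$ for which
\begin{equation}\label{column}
\Phi(B_{n_1-1}\cdots B_0)<(a+C\kappa)n_1+CS_{n_1}\zeta_0(x)
\end{equation}
outside a compact subset of the cube of relative volume less than $\kappa$. By compactness, finitely many models suffice for all $x$.

Since $f$ has countably many periodic points, every point has arbitrarily small neighborhoods whose boundary is null for all non-atomic invariant measures \cite{Kul,Lin}. The compact set $\G(f,K)$ consists of non-atomic measures. So Rokhlin's construction, carried out with such neighborhoods, gives a tower valid for all of them. That is, there are a compact set $Y$ near $K$, with $Y,f(Y),\dots,f^{n_1}(Y)$ disjoint, and a continuous $\zeta_1:M\to[0,1]$ supported in ${\rm int}\,Y$, such that $n_1\nu(\zeta_1)>1-\kappa$ on $\G(f,K)$.

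Let $\rho\to0$. Cover a neighborhood of $\supp\zeta_1$ by disjoint coordinate cubes of side $\rho$, omitting those that meet the boundaries of the charts used. In each cube rescale the model of its center. Define $f_\rho=f^{t+1}\circ k_t\circ f^{-t}$ on the $t$-th image of the cube for $0\le t<n_1$, and $f_\rho=f$ elsewhere. Then $f_\rho$ is $(\eps+o(1))$-close to $f$ in $C^1$, and $O(\rho)$-close in $C^0$. The oscillation of $Df_\rho$ at distances $o(\rho)$ is $o(1)$.

There is a $\rho^{-2}$-Lipschitz function $\psi_\rho:M\to[0,1]$, supported in $Y$, with two properties. Its support has relative measure at most $C\kappa$ in every ball of radius $\rho^{1/2}$. At each point of $\supp\zeta_1$ where $\psi_\rho<1$, the matrix $Df_\rho^{n_1}$ satisfies \eqref{column}.

Let $h_0$ be a layer of scale $\rho_0=\rho^{1/10}$, so of amplitude $\sigma=\rho_0^3$. Multiply its displacement by a fixed cutoff, which vanishes near $f(Y)\cup\dots\cup f^{n_1-1}(Y)$ and equals $1$ outside a slightly larger set. Let $h$ be as in Proposition \ref{unif}, with $\ell=R_0\log(1/\rho)$ and $R_0\ge3$ large. Our perturbation is
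$$
g=h\circ h_0\circ f_\rho .
$$
At the same points of $\supp\zeta_1$, the matrix $Dg^{n_1}$ satisfies \eqref{column} up to $o(1)$. With $C_2$ a large constant independent of $\kappa$, put
$$
\psi_1=\zeta_0-\kappa,\qquad\psi_2=1-\kappa-n_1\zeta_1,\qquad\psi_3=n_1\psi_\rho-C_2\kappa .
$$

\begin{claim}
There are $\eta,c>0$, a compact neighborhood $W'$ of $K$, and $R_0$, with the following property. For every $R_1$, every small $\rho$, every value of $h$, and every $n\in[\ell,R_1\ell]$,
$$
\mathbb E_{h_0}\Leb\{x:\ x_0,\dots,x_n\in W',\ S_n\psi_i\ge-\eta n\}\le e^{-cn},\qquad i=1,2,3 .
$$
\end{claim}

Assume the Claim, and take a neighborhood $W\Subset W'$ of $K$. For a small fixed $s>0$, Markov's inequality gives $\cL_n(g,W',s\psi_i)\le e^{-s\eta n/2}$ for all these $n$ and $i$, with probability tending to one. Proposition \ref{unif}, applied with $f'=h_0\circ f_\rho$ and tolerance $s\eta/4$, then gives $g$ with $P(g,W,s\psi_i)<0$. So every $\nu\in\G(g,W)$ has $\nu(\psi_i)<0$ for $i=1,2,3$.

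The set $G=\{x\in\supp\zeta_1:\psi_\rho(x)<1\}$ has return times at least $n_1$, and $n_1\nu(G)\ge1-C\kappa$. Also $\nu(\zeta_0)<\kappa$. Cut long orbits into the segments of length $n_1$ that start in $G$, and the remaining segments. Subadditivity and \eqref{column} give $\Phi(g,\nu)\le a+C\kappa<a_*$. This proves Theorem \ref{pert}.

\subsection{Proof of the Claim}
Probabilities refer to both $h_0$ and the initial point. Let $T$ be about $\log(1/\rho_0)/(50\log L)$, so that $n/T$ is bounded. A time $t$ is \emph{isolated} if $x_t$ is at distance greater than $C\rho_0$ from all other points of the orbit. Divide $[0,n]$ into intervals of length $T$, and let $\cD$ be the union of those containing a non-isolated time. There are boundedly many possibilities for $\cD$. Fix one.

\smallskip
\emph{Step 1: independent noise.} The parameters of $h_0$ used at an isolated time are used at no other time. They can therefore be exchanged with independent copies. So on the event that this $\cD$ occurs, the orbit has the same law as in the \emph{hybrid process}, which uses an independent copy of $h_0$ at each time outside $\cD$.

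\smallskip
\emph{Step 2: removing $f_\rho$.} Divide the complement of $\cD$ into intervals of length $L_0=\lfloor\sqrt{\log(1/\rho)}\rfloor$. In each, mark the first time $t$ at which the cutoff equals $1$ at $f_\rho(x_t)$. It occurs within $n_1$ steps, so there are $e^{o(n)}$ possible lists of marked times. Fix a list, and fix the noise at all other times. At a marked time, the point after the noise has conditional density at most $C\sigma^{-d}$, carried by a ball of radius $C\sigma$.

Define a random sequence $\bg$ as follows. Between consecutive marked times not separated by $\cD$, replace $f_\rho$ by $f$. At marked times, replace the noise by $x\mapsto\pi(x+C'\sigma\omega)$, with $C'$ large and $\omega$ independent and uniform in the unit ball. Between marked times the two processes drift apart by at most $O(\rho)L^{3L_0}\le\rho^{1/2}\ll\sigma$. So the joint density of the initial point and the points after the marked noises is, for the hybrid process, at most $C^{n/L_0}$ times that for $\bg$. Orbits with the same such points stay $\rho^{1/2}$-close.

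By Lemma \ref{Z}(3), the probability of any set of hybrid orbits is therefore at most $e^{o(n)}$ times the supremum, over these sequences $\bg$, of $Z$ of its $\rho^{1/2}$-neighborhood. All the $g_t$ are $2\eps$-close to $f$. They are $o(1)$-close to $f$ outside boundedly many intervals, of total length $|\cD|+o(n)$.

\smallskip
\emph{Step 3: twins.} Call two disjoint intervals of length $T$ in $[0,n]$ \emph{twins} if the orbit on one is $\rho_0^{1/3}$-close to the orbit on the other. Take a maximal family of pairs of twins, with all intervals disjoint, and let $q$ be the number of pairs. We show that
\begin{equation}\label{twins}
|\cD|\le C_3(q+1)T
\end{equation}
for an absolute constant $C_3$. A non-isolated time $t$ has a partner $t'$ with $|t'-t|\ge3T$ and $d(x_{t+s},x_{t'+s})\le\rho_0^{2/5}$ for $|s|\le3T$. If the original return is shorter, take a multiple of it, of length at most $6T$.

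Let $U$ be the $7T$-neighborhood of the chosen intervals and of $\{0,n\}$. If $t\notin U$, maximality forces $t'\in U$. Suppose that $t_1,t_2\notin U$ satisfy $|t_1-t_2|\ge3T$ and $|t'_1-t'_2|\le T$. Then the intervals starting at $t_1+t'_2-t'_1$ and at $t_2$ would be new twins, which is impossible. So the non-isolated times are covered by $C(q+1)$ intervals of length $T$. This gives \eqref{twins}.

\smallskip
\emph{Step 4: a large $\cD$ is unlikely.} Fix $\eta_1\ll\chi/C_3$. By (R1) and Lemma \ref{Z}(3), long test integrals with $\phi=0$ are at most $e^{\eta_1m}$ for all sequences close to $f$. So we may fix the parameters of Section \ref{discs}, with tolerance $\eta_1$ and $b_0$ large, such that Proposition \ref{select} and Corollary \ref{cover} apply to all sequences $2\eps$-close to $f$. This is the last smallness condition on $\eps$. It involves only $f$ and a fixed neighborhood of $K$. Take $T$ to be a multiple of $b_R$.

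Fix the positions of the twins; there are $e^{o(n)}$ choices. On the earlier interval of each pair, fix a pattern for each segment of length $b_R$; there are at most $e^{\eta_1qT}$ choices. Because of the margin in Lemma \ref{runs}, the same patterns are valid on the later intervals. Give the sign $-$ to $F$-runs, and the sign $+$ to $E$-runs and exceptional segments. One sign occupies at least half of the total length. By time reversal, suppose that it is $+$.

Omit the segments of sign $+$ in the later intervals. Cover every other segment of the twins by rigid sets of its sign, and cover the intervals outside the twins by conflict-free sets. Concatenate these sets, fix a cell at each junction, and keep only the orbits with the prescribed twins. The resulting sets are conflict-free. Indeed, two members that are horizontal at time $0$ are horizontal at each junction, by induction. On an omitted segment this holds because they stay $r/2$-close on its earlier twin, and hence $r$-close on the segment itself.

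Each omitted segment contributes only its weight $1/J$. By (R1), the intervals outside the twins contribute at most $e^{C\eta_1|\cD|+o(n)}$. Hence the covering number is at most
$$
\exp\big(C\eta_1|\cD|+C\eta_1qT-\chi qT/2+o(n)\big).
$$
Fix $\theta>0$, and take $R_0$ so large that $\theta n\ge2C_3T$. If $|\cD|\ge\theta n$, then \eqref{twins} gives $qT\ge|\cD|/(2C_3)$. So this case has probability at most $e^{-\chi\theta n/(8C_3)+o(n)}$.

\smallskip
\emph{Step 5: the case $|\cD|<\theta n$.} For $i=1,2$, choose $\eta>0$ and small neighborhoods $W'\Subset W''$ of $K$ such that $\nu(\psi_i+2\eta)<0$ on $\G(f,W'')$. By Lemma \ref{G}(2), $P(f,W'',s(\psi_i+2\eta))<-3c$ for some $s,c>0$. Use this bound where $g_t$ is $o(1)$-close to $f$, and the trivial bound elsewhere. By Step 2, the event in the Claim has probability at most $e^{-3cn+C\theta n+o(n)}$. This is at most $e^{-2cn}$ if $\theta$ is small.

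For $i=3$, use the hybrid process. At a time $t\notin\cD$, the conditional probability that $x_{t+1}\in\supp\psi_\rho$ is at most $C\kappa$. It is zero unless $f(x_t)$ is close to $Y$, which happens at most once in $n_1$ steps. By Azuma's inequality, outside an event of exponentially small probability there are at most $2C\kappa n/n_1$ such entrances. If $\theta\le\kappa/n_1$, the times in $\cD$ add at most $\kappa n/n_1$ more. For large $C_2$ this gives $S_n\psi_3<-\kappa n$.

None of the exponential rates depends on $\rho$, $R_0$ or $R_1$. Decreasing $\eta$ and $c$ if necessary, we obtain the Claim. \qed

\end{document}
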